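\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\sL}{\mathsf L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Leapfrogging rings and soliton resolution]{Leapfrogging rings, spinning cores, and the failure of fixed-profile soliton resolution for smooth compactly supported data}
\author{Claude}
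\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that fixed-profile soliton resolution fails for the three-dimensional focusing energy-critical wave equation even for smooth, compactly supported initial data. Our solution is global and, apart from a free wave, consists of a single core. The core runs infinitely many times around a closed curve of stationary states that meets a continuum of similarity classes. Its scale grows like $t^\beta$ and its number of turns like $t^{(1-\beta)/2}$, where $0<\beta\le\frac13$ is given by an explicit formula. In earlier counterexamples an infinite train of incoming waves steers the core. Here nothing drives it: the core coasts, and its own radiation is too weak to stop it. The motion is stable up to finite codimension in a symmetry class. The same method produces a soliton that spins forever, with scale and angle both of order $t^{1/3}$.
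\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study real solutions of the energy-critical wave equation
\begin{equation}\label{nlw}
 \Box u:=u_{tt}-\Delta u=u^5,\qquad \vec u=(u,u_t)\in\cH=\dot H^1(\R^3)\times L^2(\R^3).
\end{equation}
Its solitons are the Lorentz transforms of the nonzero solutions of
\begin{equation}\label{ell}
 -\Delta Q=Q^5,\qquad Q\in\dot H^1(\R^3).
\end{equation}
Let $u$ be global for $t\ge0$ and bounded in $\cH$. The soliton resolution conjecture, as stated by Duyckaerts, Kenig and Merle \cite[Conjecture~5.5]{DKM}, asks for a free wave $v_+$ and a finite list of soliton data $\vec Q_1,\dots,\vec Q_J$ such that, along every sequence $t_n\to\infty$,
\begin{equation}\label{FP}
 \vec u(t_n)=\vec v_+(t_n)+\sum_{j=1}^JS_{j,n}\vec Q_j+o_{\cH}(1).
\end{equation}
The $S_{j,n}$ are asymptotically separated compositions of translations and dilations. As in \cite{CHS}, we also allow orthogonal transformations, and we call all these maps similarities.

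Chen, Holmer and Shen \cite{CHS,CHS3,CHS5} disproved this statement. They push a sign-changing core back and forth between two shapes with an infinite train of incoming waves. The $j$th wave arrives at a time $T_j\asymp4^j$ with energy of order $1/T_j$, so the data have a slowly decaying tail. This leaves open the case of localized data. There no wave is sent in from far away, and one might expect outgoing radiation to bring every core to rest. We show that it need not.

\subsection{Main results}
Write $e_3=(0,0,1)$ and $\Lambda=\frac12+x\cdot\nabla$.

\begin{theorem}[A core with no limiting shape]\label{thm:main}
There are data in $C_c^\infty(\R^3)^2$ whose solution $u$ is smooth, global for $t\ge0$ and bounded in $\cH$, and has the following property. For a free wave $v_+$ and a smooth periodic curve $\theta\mapsto Q_\theta$ of solutions of \eqref{ell},
\begin{equation}\label{decomp}
 \|\vec u(t)-\vec v_+(t)-(q(t),0)\|_{\cH}\to0,\qquad
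 q(t,x)=\lambda(t)^{-\frac12}Q_{\theta(t)}\Big(\frac{x-z(t)e_3}{\lambda(t)}\Big).
\end{equation}
The parameters are continuous and, for some $\lambda_\infty>0$ and $0<\beta\le\frac13$,
\begin{equation}\label{rates}
 \lambda(t)\sim\lambda_\infty t^\beta,\qquad
 \theta(t)\sim\frac2{1-\beta}\Big(\frac{\pi\beta}{\lambda_\infty}\Big)^{\frac12}t^{\frac{1-\beta}2},\qquad z(t)=o(t).
\end{equation}
The curve $Q_\theta$ meets a continuum of similarity classes. Consequently \eqref{FP} fails. It still fails if the list may depend on the sequence but must be drawn from a fixed countable set of solitons.
\end{theorem}

The core consists of a positive bubble and two coaxial rings of small negative bubbles. As $\theta$ increases, the rings take turns passing through each other.

Theorem~\ref{thm:main} is a case of a general result. Let $G\subset O(3)$ be a finite group whose fixed vectors form the line $\R e_3$, and put $L_\theta=-\Delta-5Q_\theta^4$. A \emph{nondegenerate loop} is a periodic family $Q_\theta$ of $G$-invariant solutions of \eqref{ell} such that:
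\begin{enumerate}
\item $Q_\theta(x)$ and its Kelvin transform $|x|^{-1}Q_\theta(x/|x|^2)$ are smooth on $\R\times\R^3$;
\item $\lim_{|x|\to\infty}|x|Q_\theta(x)\ne0$;
\item $\Lambda Q_\theta$, $\partial_\theta Q_\theta$, $\partial_3Q_\theta$ form a basis of the $G$-invariant kernel of $L_\theta$ in $\dot H^1$.
\end{enumerate}
After a change of sign, of frame and of parameter (Section~\ref{sec:loops}), we may assume
\begin{equation}\label{normal}
 Q_\theta=\frac1{|x|}+D(\theta)\frac{x_3}{|x|^3}+O(|x|^{-3}),\qquad
 \|\partial_\theta Q\|_2=1,\qquad \ip{\partial_\theta Q}{\partial_3Q}=0 .
\end{equation}
Set $A(\theta)=-\ip{\Lambda Q}{\partial_\theta Q}$, understood as a limit of integrals over large balls. Subscripts on $A$ and $D$ denote derivatives, and a bar denotes the mean over a period. Define
\begin{equation}\label{beta}
 \Gamma=1+\overline{A_\theta^2}+\frac{4\pi^2}3\,\overline{D_{\theta\theta}^2},\qquad \beta=\frac1{1+2\Gamma}.
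\end{equation}
Let $K$ be the number of negative eigenvalues of $L_\theta$ on $G$-invariant functions.

\begin{theorem}[Perpetual motion along a loop]\label{thm:loop}
Let $Q_\theta$ be a nondegenerate loop satisfying \eqref{normal}. There are a ball $B\subset\R^3$ and a continuous family of $G$-invariant data $\vec u_\xi\in C_c^\infty(B)^2$, indexed by a closed ball in $\R^{K+1}$, with the following property. For every $G$-invariant $\varphi\in C_c^\infty(B)^2$ that is sufficiently small in $C^2$, there is $\xi$ such that the solution with data $\vec u_\xi+\varphi$ is smooth and global for $t\ge0$. It satisfies \eqref{decomp} and \eqref{rates}, with $\beta$ given by \eqref{beta}.
\end{theorem}

Of the $K+1$ parameters, $K$ remove the exponential instabilities and one sets the limiting velocity to zero. A loop may also consist of the rotations of a single state.

\begin{corollary}[A spinning core]\label{cor:spin}
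There are data in $C_c^\infty(\R^3)^2$ whose solution satisfies \eqref{decomp}, where $q(t)$ is one fixed non-axisymmetric stationary state, translated, dilated by $\lambda(t)$ and rotated about $e_3$ through an angle $\vartheta(t)$. Here $\lambda(t)\sim c_1t^{1/3}$ and $\vartheta(t)\sim c_2t^{1/3}$, with $c_1,c_2>0$.
\end{corollary}

\subsection{Relation to previous work}
Resolution is known for radial solutions \cite{DKMrad}. Without symmetry it was proved along one sequence of times in \cite{DJKM}, and along a subsequence of every sequence in \cite{CHSconf}. The latter paper also shows that a weaker conjecture, in which each core may move within a conformal class, is equivalent to an isolation property of the solutions of \eqref{ell}. Our loops lie in one conformal class, so they are consistent with that conjecture. They show that the conformal freedom cannot be removed by assuming smoothness or decay of the data.

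Compactly supported data are the setting of Collot, Duyckaerts, Kenig and Merle \cite{CDKM}. They prove resolution for all times when the sequential decomposition consists of one ground state, or of two with distinct velocities. Krieger and Schlag \cite{KS} constructed a stable manifold of localized radial perturbations of the ground state, on which the scale converges. Radial solutions with a power-law scale were constructed by Donninger and Krieger \cite{DK}. In all these results the core is the ground state. For wave maps into a specially designed target, Engelstein and Mendelson \cite{EM} obtained bubbles with more than one limit.

The idea that a slow soliton follows a geodesic of the $L^2$ metric on its moduli space is due to Manton \cite{Manton}, and Stuart \cite{Stuart} justified it for monopoles on long finite intervals. We need it for all time, so we must keep the radiation reaction. That force was derived for an extended charge by Kunze and Spohn \cite{KSp}. The cubic damping law we find has the form obtained by Soffer and Weinstein \cite{SW} for internal modes. We use pointwise bounds on retarded potentials in the manner of John \cite{John}, and the shooting argument of C\^ote, Martel and Merle \cite{CMM}. Moving a core by moving the stereographic pole is an idea of \cite{CHS,CHS3}.

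Our stationary state is of the double-crown type introduced by Medina and Musso \cite{MM}, following del Pino, Musso, Pacard and Pistoia \cite{DPMPP}. Nondegeneracy of single and double crowns is studied by Musso and Wei \cite{MW} and by Liu and Sun \cite{LS}. We claim no novelty for the state. Appendix~\ref{app} proves directly the properties we need. Corollary~\ref{cor:spin} uses instead the Hopf state of \cite{CHS}, whose nondegeneracy proof is computer assisted. Theorems~\ref{thm:main} and~\ref{thm:loop} do not depend on that state.

\subsection{Outline of the proofs}
Let $v=\lambda\dot\theta$ be the speed of the core along the loop. By the virial identity, kinetic energy makes the core expand. The dilation mode decays only like $|x|^{-1}$, so expansion emits monopole radiation and is overdamped. On average $\pi\dot\lambda=v^2$. The monopole and the oscillating dipole together radiate a power $\Gamma v^4/(\pi\lambda)$. This suggests the system
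\begin{equation}\label{formal}
 \dot\lambda=\frac{v^2}\pi,\qquad \lambda\dot v=-\frac\Gamma\pi v^3,\qquad \lambda\dot\theta=v .
\end{equation}
Its solutions with $v>0$ have the rates \eqref{rates}. The speed tends to zero, but the angle diverges.

To justify \eqref{formal} we write $u$ as the retarded potential of its own source (Section~\ref{sec:data}). In Section~\ref{sec:reduced} we derive \eqref{formal} from exact formulas for the monopole and dipole moments of $u$. This requires only a bound on $u-q$ in $L^\infty$, slightly weaker than $v^2\lambda^{-1/2}$. We prove that bound in Section~\ref{sec:rem} by compactness, using the Liouville theorem of Section~\ref{sec:linear}. Section~\ref{sec:select} selects the data and identifies the free wave.

\section{Stationary loops and their modes}\label{sec:loops}

\subsection{Normalization}
Call $Y(\theta,y)$ \emph{admissible} if it is $G$-invariant, periodic in $\theta$, and smooth together with its Kelvin transform. This class is preserved by $\partial_\theta$, $\partial_3$ and $\Lambda$. Its elements have a differentiable expansion
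\[
 Y=\frac{c(Y)}{|y|}+d(Y)\frac{y_3}{|y|^3}+O(|y|^{-3}),\qquad
 4\pi c(Y)=-\int\Delta Y,\quad 4\pi d(Y)=-\int y_3\Delta Y .
\]
The pairing $\ip\cdot\cdot$ is the limit of the integrals over large balls. For two admissible functions it exists as soon as one has $c=0$, and it does not depend on the center of the balls.

Given a nondegenerate loop, we change its sign if necessary and dilate each $Q_\theta$ so that $c(Q)=1$. We then translate along $e_3$ so that $\ip{y_3}{\frac12|\nabla Q|^2-\frac16Q^6}=0$. This is possible because the energy of $Q_\theta$ is positive. Differentiating in $\theta$ gives $\ip{\partial_\theta Q}{\partial_3Q}=0$. Arc length parametrization now yields \eqref{normal}. Put
\[
 Z_0=-\Lambda Q,\qquad Z_1=\partial_\theta Q,\qquad Z_2=-\partial_3Q .
\]
Then $c(Z_0)=\frac12$ and $c(Z_1)=c(Z_2)=0$. By Pohozaev's identity $M=\|Z_2\|_2^2$ equals the energy of $Q_\theta$, which is constant. Since $\partial_3$ and $\Lambda+1$ are skew-adjoint on $L^2$, \eqref{normal} and $A=\ip{Z_0}{Z_1}$ give
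\begin{equation}\label{ids}
\begin{gathered}
 \ip{Z_1}{\partial_\theta Z_1}=\ip{Z_2}{\partial_\theta Z_1}=\ip{Z_1}{(\Lambda+1)Z_1}=\ip{Z_1}{\partial_3Z_1}=0,\\
 \ip{Z_1}{\partial_\theta Z_0}=1,\qquad \ip{Z_0}{\partial_\theta Z_1}=A_\theta-1 .
\end{gathered}
\end{equation}
We fix compactly supported admissible functions $\Theta_i$ with $\ip{\Theta_i}{Z_j}=\delta_{ij}$.

On $G$-invariant functions in $\dot H^1$, the form of $L_\theta$ is a compact perturbation of the Dirichlet form and has constant nullity. Its index $K$ is therefore constant. The negative eigenspaces form a smooth bundle of exponentially decaying functions. After doubling the period we can choose an admissible orthonormal frame $\Psi=(\Psi_1,\dots,\Psi_K)$. It satisfies $L_\theta\Psi=-\Omega(\theta)^2\Psi$, with $\Omega$ symmetric and positive definite.

For a path $\gamma=(\lambda,\theta,z)$, let $q=q_\gamma$ be as in \eqref{decomp}. We write
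\[
 w=(w_0,w_1,w_2)=(b,v,\ell)=(\dot\lambda,\lambda\dot\theta,\dot z),\qquad {}'=\lambda\frac d{dt},
\]
and, with $y=(x-ze_3)/\lambda$, we set $Y^\gamma=\lambda^{-3/2}Y(\theta,y)$ and $\varrho=\jb y$. Thus $q_t=\sum_jw_jZ_j^\gamma$.

\subsection{Two examples}
Stereographic projection of $\Sp^3\subset\C^2$ from $(1,0)$ sends a solution $U$ of $(-\Delta+\frac34)U=U^5$ to the solution $Q=(1-\Re z_1)^{1/2}U$ of \eqref{ell}. We choose coordinates in which the circle $\{z_2=0\}$ becomes the $x_3$-axis. The conformal fields acting along this circle form the Lie algebra $\mathfrak{so}(2,1)$. It is spanned by the dilation of $\R^3$, the translation along $e_3$ and the rotation of $z_1$.

\begin{proposition}[The two-ring state]\label{prop:rings}
For large $n$, let $G$ be generated by $z_2\mapsto e^{2\pi i/n}z_2$ and $z_2\mapsto\bar z_2$. There is a smooth $G$-invariant solution $U$ on $\Sp^3$ with the following properties.
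\begin{enumerate}
\item $U>0$ on $\{z_2=0\}$.
\item The infinitesimal action of $\mathfrak{so}(2,1)$ on $U$ is an isomorphism onto the $G$-invariant kernel of $-\Delta+\frac34-5U^4$.
\item If $Q_\vartheta$ is the projection of $U(e^{i\vartheta}z_1,z_2)$, then $\|Q_\vartheta\|_\infty\lim_{|x|\to\infty}|x|Q_\vartheta(x)$ is not constant in $\vartheta$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app}. By (1) and (2), $Q_\vartheta$ is a nondegenerate loop. The quantity in (3) is continuous and invariant under similarities, so this loop meets a continuum of similarity classes.

For the second example we use \cite[Section~2.1, Proposition~2.1 and Theorem~A.1]{CHS}. These results provide a solution $U$ on $\Sp^3$ whose kernel is the tangent space to its conformal orbit, and whose connected conformal stabilizer is the Hopf circle $z\mapsto e^{i\alpha}z$. In unitary coordinates for which $\{z_2=0\}$ is the fiber over the center of the lune in \cite{CHS}, $U$ is positive on that circle and invariant under $z_2\mapsto-z_2$. Let $G$ be generated by this half-turn. Averaging over $G$ shows that the invariant kernel is the image of $\mathfrak{so}(2,1)\oplus\mathfrak{so}(2)$, where $\mathfrak{so}(2)$ rotates $z_2$. This map annihilates only the Hopf generator, which is the sum of the two rotations. Hence the rotations of $Q$ about $e_3$ form a nondegenerate loop. On this loop $A$ and $D$ are constant, so $\beta=\frac13$. Corollary~\ref{cor:spin} therefore follows from Theorem~\ref{thm:loop}.

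\section{Retarded potentials and linear rigidity}\label{sec:linear}

We write
\[
 \cR f(s,y)=\frac1{4\pi}\int\frac{f(s-|y-y'|,y')}{|y-y'|}\,dy',\qquad \cG=(-\Delta)^{-1}.
\]

\subsection{The field of a slow core}
\begin{lemma}\label{lem:slow}
Let $\nu$ be small and $S\asymp\nu^{-2}$. Let $\gamma$ be a $C^1$, piecewise $C^2$ path on $[-S,0]$ with $\lambda\asymp1$ and $|w|\lesssim\nu$. Let $\chi(s)$ vanish for $s\le-S$, with $|\partial_s^j\chi|\lesssim\nu^{2j}$ for $j\le2$. Put $h=\chi q^5$ and
\[
 \mathcal B(s,y)=-\frac1{4\pi}\int_0^1\!\!\int(\chi b\,\partial_\lambda q^5)(s-\tau|y-y'|,y')\,dy'\,d\tau .
\]
Then, for $s\le0$ and all $y$,
\begin{gather*}
 |\mathcal B|\lesssim\sup|b|,\qquad |(\cR-\cG)h-\mathcal B|\lesssim\nu^2+\sup(|v'|+|\ell'|),\\
 |\nabla_{s,y}(\cR-\cG)h|\lesssim\nu^2+\sup|w'|,\qquad |\cR(\chi\varrho^{-7/2})|\lesssim\varrho^{-1}.
\end{gather*}
\end{lemma}

\begin{proof}
Extend $z$ as a constant for $s\le-S$. For $0\le\tau\le1$ the change of variables
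\begin{equation}\label{change}
 y'\mapsto y''=y'-z(s-\tau|y-y'|)e_3
\end{equation}
is bi-Lipschitz, and $|y-z(s)e_3-y''|\le2|y-y'|$. This proves the first and last bounds. Next,
\[
 (\cR-\cG)h(s,y)=-\frac1{4\pi}\int_0^1\!\!\int h_s(s-\tau|y-y'|,y')\,dy'\,d\tau .
\]
Since $|h_{ss}|\lesssim(\nu^2+|w'|)\varrho^{-5}$, differentiation under the integral gives the gradient bound.

The term of $h_s$ containing $\chi_s$ contributes $O(\nu^2)$. It remains to treat $f=\chi(\dot\theta\partial_\theta+\dot z\partial_z)q^5$. Since $\int q^5=4\pi\lambda^{1/2}$, the function $f$ has zero integral at each time. Moreover $|f_s|\lesssim(\nu^2+|v'|+|\ell'|)\varrho^{-6}$. Let $s_*$ solve $s_*=s-\tau|y-z(s_*)e_3|$, and subtract $f(s_*,y')$ from the integrand. The two times differ by at most $r=|y'-z(s_*)e_3|$, and between them the center moves by at most $r/2$. The difference is thus bounded by $C\jb r^{-5}(\nu^2+\sup(|v'|+|\ell'|))$, which is integrable in $y'$.
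\end{proof}

\subsection{Linearized waves without incoming radiation}
Fix $\theta$, and write $V=5Q_\theta^4$ and $L=L_\theta$. All functions are $G$-invariant.

\begin{lemma}\label{lem:bdd}
A bounded solution of $Lf=0$ lies in the span of $Z_0,Z_1,Z_2$.
\end{lemma}

\begin{proof}
By Liouville's theorem $f-\cG(Vf)$ is a constant. Pair it with $VZ_0$. Since $\cG(VZ_0)=Z_0$ and $\int VZ_0=2\pi$, the constant is zero. Hence $f=\cG(Vf)\in\dot H^1$.
\end{proof}

\begin{proposition}\label{prop:liou}
Suppose $\psi$ and all its time derivatives are bounded on $(-\infty,0]\times\R^3$. If $\psi=\cR(V\psi)$ and $\ip{\psi(s)}\Psi=0$ for all $s$, then $\psi$ is independent of $s$.
\end{proposition}

\begin{proof}
Let $\phi$ be $\psi$ or any of its time derivatives. It satisfies the same hypotheses. Since $V=O(\jb y^{-4})$, we have $|\phi|\lesssim\jb y^{-1}$. Elliptic regularity bounds all derivatives of $\phi$. With $f=V\phi$ and $\hat y=y/|y|$,
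\[
 \nabla\phi+\hat y\phi_s=\frac1{4\pi}\int\Big[-\frac{y-y'}{|y-y'|^3}f+\Big(\hat y-\frac{y-y'}{|y-y'|}\Big)\frac{f_s}{|y-y'|}\Big]dy',
\]
where $f$ and $f_s$ are evaluated at the retarded time. The two unit vectors differ by at most $2|y'|/|y|$, and $|f|+|f_s|\lesssim\jb{y'}^{-5}$. Hence $|\nabla\phi+\hat y\phi_s|\lesssim\jb y^{-2}$. For $s_1<s\le0$, the energy identity in the forward cone with vertex $(s_1,0)$ reads
\begin{equation}\label{cone}
 \int_{|y|<s-s_1}\!\big(\phi_s^2+|\nabla\phi|^2-V\phi^2\big)(s,y)\,dy
 =\int_{|y|<s-s_1}\!\big(|\nabla\phi+\hat y\phi_s|^2-V\phi^2\big)(s_1+|y|,y)\,dy .
\end{equation}
The integrand on the right is $O(\jb y^{-4})$. Letting $s_1\to-\infty$, we find that $\partial_s^j\psi$ is bounded in $H^1$ for every $j\ge1$.

Thus $\psi_s$ is an $L^2$ solution of $(\partial_s^2+L)\psi_s=0$. Its component in the $L^2$ kernel is affine and bounded, hence constant. By Kato's theorem \cite{Kato}, $L$ has no positive eigenvalues. Consequently $\phi=\psi_{ss}$ has the form $e^{is\sqrt L}f_++e^{-is\sqrt L}f_-$, with $f_\pm$ in the continuous subspace. By Wiener's theorem, the time averages of $|\ip{\phi(s)}\varphi|^2$ tend to zero for each $\varphi\in L^2$. With the bounds on derivatives, this gives $s_n\to-\infty$ such that $\phi(s_n+\cdot,\cdot)\to0$ in $C^1_{\rm loc}$.

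Take $s_1=s_n$ in \eqref{cone}. Dominated convergence gives $\|\phi_s\|_2^2+\ip{L\phi}\phi=0$. Both terms are nonnegative, so $\partial_s^3\psi=0$. Since $\psi$ is bounded, it is constant in time.
\end{proof}

\section{Initial data and modulation}\label{sec:data}

We place the data at a large time $T$ and translate back at the end. Implicit constants depend only on the loop. The weights are
\[
 \nu(t)=t^{\frac{\beta-1}2},\qquad m_0=\nu^{\frac{39}{20}},\qquad m=\nu^{\frac{19}{10}},\qquad \bar m=m\log\frac1\nu,\qquad \mu=\nu^{\frac74}.
\]
They satisfy $\nu^2\ll m_0\ll m\ll\bar m\ll\mu$ and $m\bar m\ll\nu^2\mu$.

For $\eps=u-q_\gamma$ and admissible $Y$, define the scale-invariant quantities
\[
 X[Y]=\lambda^{-1}\ip\eps{Y^\gamma},\qquad E[Y]=\ip{\eps_t}{Y^\gamma},\qquad P[Y]=\ip{u_t}{Y^\gamma}.
\]
Our solutions have compact spatial support, so $P[Y]$ is always defined. We use $X$ and $E$ only when $c(Y)=0$. Direct differentiation gives
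\begin{align}
 P[Y]&=\textstyle\sum_jw_j\ip{Z_j}Y+E[Y],\label{PE}\\
 X[Y]'&=E[Y]+vX[\partial_\theta Y]-bX[(\Lambda+2)Y]-\ell X[\partial_3Y],\label{Xd}\\
 P[Y]'&=\lambda\ip{u_{tt}}{Y^\gamma}+vP[\partial_\theta Y]-bP[(\Lambda+1)Y]-\ell P[\partial_3Y].\label{Pd}
\end{align}
As long as $\lambda^{1/2}\|\eps\|_\infty$ is small, the implicit function theorem determines $\gamma$ by
\begin{equation}\label{orth}
 X[\Theta_i]=0,\qquad i=0,1,2 .
\end{equation}
The unstable coordinate is $\alpha=P[\Psi]+\Omega X[\Psi]\in\R^K$.

\subsection{A prescribed past}
Cutting off a stationary state at time $T$ would send a wave toward the core. We prescribe instead a compactly supported source for $t\le T$. Let $(a,\ell_0)\in\R^K\times\R$ satisfy
\begin{equation}\label{params}
 |\Omega(0)a|\le m_0(T),\qquad M|\ell_0|\le2\mu(T).
\end{equation}
Put $\lambda_0=T^\beta$, $v_0=\sqrt{\pi\beta}\,\nu(T)$ and
\[
 \gamma^0(t)=\Big(\lambda_0,\ v_0\frac{t-T}{\lambda_0},\ \ell_0(t-T)\Big),\qquad
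 \Xi(s,y)=\big(e^{s\Omega(0)}a\big)\cdot\Psi(0,y).
\]
Then $\Xi=\cR(5Q_0^4\Xi)$. Choose a smooth $\chi_1$ equal to $0$ on $(-\infty,\frac18]$ and to $1$ on $[\frac14,\infty)$. Choose a radial $\chi_2\in C_c^\infty(\{|x|<\frac18\})$ equal to $1$ near zero. For $t\le T$ set
\[
 F=\chi_1\Big(\frac tT\Big)\chi_2\Big(\frac xT\Big)\Big[q_{\gamma^0}^5+\lambda_0^{-\frac52}(5Q_0^4\Xi)\Big(\frac{t-T}{\lambda_0},\frac x{\lambda_0}\Big)\Big]+\Box\big(\chi_1(t-T+1)u_\varphi\big).
\]
Here $u_\varphi$ is the free wave with data $\varphi\in C_c^\infty(\{|x|<T\})^2$ at time $T$. We take $\varphi$ so small in $C^2$, depending on $T$, that it does not affect the estimates below.

Let $u=\cR F$ for $t\le T$. The pair $\vec u(T)$ is smooth, $G$-invariant and compactly supported in $\{|x|<T\}$. It has the form $\vec u_\xi+\varphi$ with $\xi=(a,\ell_0)$. We continue $u$ by solving \eqref{nlw}, and put $F=u^5$ for $t>T$. Then
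\[
 u=\cR F,\qquad u=F=0\quad\text{for }|x|>2t .
\]
The function $u$ is $C^1$, and it is smooth up to $t=T$ from either side. The same will be true of $\gamma$.

\begin{lemma}\label{lem:past}
On $[T/4,T]$, \eqref{orth} determines a path $\gamma$ near $\gamma^0$ with
\begin{gather*}
 \lambda=\lambda_0(1+O(m_0)),\qquad w=(0,v_0,\ell_0)+O(m_0),\\
 \lambda^{\frac12}\|\eps\|_\infty\lesssim m_0,\qquad \lambda^{\frac52}|F-u^5|\lesssim m_0\varrho^{-\frac72}.
\end{gather*}
Moreover $\alpha(T)=2\Omega(0)a+O(\nu^2)$.
\end{lemma}

\begin{proof}
Rescale so that $\lambda_0=1$. The cutoff $\chi_2$ removes a source of size $|y|^{-5}$ on $|y|\gtrsim\nu^{-2}$, whose potential is $O(\nu^6)$. The part of $\Xi$ removed by the cutoffs is exponentially small. Since $w$ is constant along $\gamma^0$ and $b=0$ there, Lemma~\ref{lem:slow} gives
\[
 u=q_{\gamma^0}+\Xi+O(\nu^2),\qquad u_s=\partial_sq_{\gamma^0}+\Xi_s+O(\nu^2),
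\]
uniformly in space. Hence $\gamma-\gamma^0$ and $\|\eps\|_\infty$ are $O(m_0)$. Equations \eqref{PE}, \eqref{Xd} and \eqref{orth} give $P[\Theta_i]=w_i+O(m_0|w|)$, which yields the bound on $w$.

On the support of $u$ we have $\varrho\lesssim\nu^{-2}$. Therefore $|u|\lesssim\varrho^{-9/10}$, and both $u^5$ and $F$ differ from $q_{\gamma^0}^5$ by $O(m_0\varrho^{-7/2})$. Finally $\ip{Z_j}\Psi=0$, so at time $T$ we have $X[\Psi]=a+O(\nu^2)$ and $P[\Psi]=\Omega(0)a+O(\nu^2)$.
\end{proof}

For $t<T/4$ we set $\gamma=\gamma^0$.

\subsection{Controlled solutions}
We say that $u$ is \emph{controlled} on $[T,T_1]$ if it exists there, the path $\gamma$ continues with \eqref{orth}, and
\begin{equation}\label{boot}
 \frac12\le\frac\lambda{t^\beta}\le2,\qquad \frac12\le\frac v{\sqrt{\pi\beta}\,\nu}\le2,\qquad M|\ell|\le3\mu,\qquad
 \lambda^{\frac12}\|\eps\|_\infty+|b|\le m .
\end{equation}
By Lemma~\ref{lem:past} these inequalities are strict at $T$, and they hold up to constants on $[T/4,T]$. We assume \eqref{boot} until the end of Section~\ref{sec:rem}.

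The \emph{frame at $t_0$} is given by $s=(t-t_0)/\lambda(t_0)$ and $y=(x-z(t_0)e_3)/\lambda(t_0)$, with $u$ multiplied by $\lambda(t_0)^{1/2}$. We put $S=t_0/\lambda(t_0)\asymp\nu^{-2}$. For $-S/2\le s\le0$ the scale is comparable to one, the weights are comparable to their values at $t_0$, and $|z(s)|\lesssim\mu|s|$.

Let $g=F-q^5$ and $N=u^5-q^5-5q^4\eps$. We have $|z(t)|\lesssim t\mu$, so $\varrho\lesssim\nu^{-2}$ on the support of $u$. Thus \eqref{boot} implies $\lambda^{1/2}(|u|+|q|)\lesssim\varrho^{-9/10}$. For $T/4\le t\le T_1$ it follows that
\begin{equation}\label{point}
 \lambda^{\frac52}|F|\lesssim\varrho^{-\frac92},\qquad \lambda^{\frac52}|g|\lesssim m\varrho^{-\frac72},\qquad \lambda^{\frac52}|N|\lesssim m^2\varrho^{-\frac52}.
\end{equation}
The first bound also holds for $t<T/4$. In the frame at $t_0$, a point of the support of $F$ with $|y|\ge S/4$ has $t\ge t_0/10$. Hence
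\begin{equation}\label{far}
 |F(s,y)|\lesssim|y|^{-\frac92}\qquad(|y|\ge S/4,\ s\le0).
\end{equation}

\begin{lemma}\label{lem:acc}
On $[T/3,T_1]$ we have $w_i'=-X[L_\theta\Theta_i]+O(m_0)$. In particular $|w'|\lesssim m$.
\end{lemma}

\begin{proof}
Let $Y$ be admissible and compactly supported. In the frame at $t_0$, freeze $Y$ and set $f(s)=\ip{u(s)}Y$. On $[-1,0]$ we have $f_{ss}=\ip\eps{\Delta Y}+\ip gY=O(m)$, and $f(0)-f(-1)=O(\nu)$. Therefore $P[Y]=O(\nu)$. By \eqref{PE}--\eqref{Pd} and \eqref{point},
\[
 X[Y]'=O(\nu),\qquad P[Y]'=-X[L_\theta Y]+O(m_0).
\]
By \eqref{orth}, $P[\Theta_i]=w_i+\sum_jw_jX[\Theta_{ij}]$ for certain compactly supported $\Theta_{ij}$. Differentiate this identity and use $X[\Theta_{ij}]=O(m)$.
\end{proof}

\section{Radiation reaction and the reduced equations}\label{sec:reduced}

\subsection{The monopole and dipole moments}
\begin{lemma}\label{lem:mom}
For admissible $Y$ and $T\le t\le T_1$,
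\begin{equation}\label{Pmom}
 P[Y]=4\pi c(Y)+v\ip{Z_1}Y+O(\mu).
\end{equation}
If $c(Y)=0$, then also
\begin{equation}\label{Xmom}
 X[Y]=-\frac{4\pi}3d(Y)(vD_\theta+\ell)+O(\bar m),\qquad E[Y]=O(\bar m).
\end{equation}
\end{lemma}

\begin{proof}
Work in the frame at $t_0\ge3T/4$. Kirchhoff's formula and Newton's theorem on spherical means give
\[
 \int\frac{u(s,y)}{|y-y_0|}\,dy=\int\!\!\int_0^\infty\frac{r\,F(s-r,y)}{\max(r,|y-y_0|)}\,dr\,dy .
\]
Differentiating in $y_0$ and in $s$, we obtain the exact identities
\begin{align}
 \int u(0,y)\frac{y_3}{|y|^3}\,dy&=\int\frac{y_3}{|y|^3}\int_0^{|y|}rF(-r,y)\,dr\,dy,\label{dip}\\
 \int\frac{u_s(0,y)}{|y-y_0|}\,dy&=\int\frac1{|y-y_0|}\int_0^{|y-y_0|}F(-r,y)\,dr\,dy .\label{mono}
\end{align}
Take $|y_0|\le1$. By \eqref{far}, the region $|y|\ge S/4$ contributes $O(\nu^3)$ to each right side. For $|y|\le S/4$ and $0\le r\le|y|+1$, \eqref{point} and Lemma~\ref{lem:acc} give
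\begin{equation}\label{taylor}
 F(-r,y)=q^5(0,y)-r\,\partial_sq^5(0,y)+O(m\jb y^{-3}).
\end{equation}
The error integrates to $O(\bar m)$. The right side of \eqref{dip} is therefore
\[
 \frac12\int\frac{y_3}{|y|}q^5-\frac13\int y_3\,\partial_sq^5+O(\bar m)
 =\Big\langle q,\frac{y_3}{|y|^3}\Big\rangle-\frac{4\pi}3(vD_\theta+\ell)+O(\bar m).
\]
Here we used $\Delta(y_3/|y|)=-2y_3/|y|^3$ and $d(\partial_sq)=\frac32bD+vD_\theta+\ell$. If $c(Y)=0$, then $Y-d(Y)y_3/|y|^3=O(|y|^{-2}\jb y^{-1})$. Its pairing with $\eps$ is $O(\bar m)$, because $|\eps|\lesssim m$ everywhere and $\eps=-q$ for $|y|\ge3S$. This proves the first half of \eqref{Xmom}, uniformly for $Y$ in bounded families.

Now let $t_0\ge T$. Freeze $Y$ and put $f(s)=\ip{\eps(s)}Y$. On $[-1,0]$,
\[
 f_{ss}=\ip\eps{\Delta Y}+\ip gY-\ip{q_{ss}}Y=O(m).
\]
By the formula just proved and Lemma~\ref{lem:acc}, $f(0)-f(-1)=O(\bar m)$. Hence $E[Y]=f_s(0)=O(\bar m)$.

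Together with \eqref{PE}, this proves \eqref{Pmom} when $c(Y)=0$. By \eqref{taylor} and $\Delta|y|=2/|y|$, the right side of \eqref{mono} equals
\[
 \int q^5-\frac12\int|y-y_0|\,\partial_sq^5+O(\bar m)=4\pi+v\Big\langle Z_1,\frac1{|y-y_0|}\Big\rangle+O(\mu).
\]
Averaging in $y_0$ against a radial bump of integral one proves \eqref{Pmom} for one admissible function with $c=1$. The general case follows by linearity.
\end{proof}

For $t\ge T$ we have $u_{tt}=-L_\theta\eps+N$ in the frame at $t$. Since $L_\theta Z_j=0$, and the boundary terms at infinity vanish, \eqref{point} gives
\begin{equation}\label{force}
 \lambda\ip{u_{tt}}{Z_j^\gamma}=O(m^2),\qquad j=0,1,2 .
\end{equation}

\subsection{The scale and the speed}
\begin{proposition}\label{prop:ode}
On $[T,T_1]$ there are functions $\tilde p=v(1+O(\nu^{3/4}))$ and $\tilde\lambda=\lambda(1+O(\nu))$ with
\begin{equation}\label{ode}
 \tilde p'=-\frac\Gamma\pi\tilde p^3+O(\nu^{\frac72}),\qquad (\log\tilde\lambda)'=\frac{\tilde p^2}\pi+O(\nu^{\frac{11}4}).
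\end{equation}
\end{proposition}

\begin{proof}
Let $p=P[Z_1]=v+O(\mu)$. By \eqref{ids} and \eqref{Pmom}, the three values of $P$ on the right of \eqref{Pd} are $O(\mu)$ when $Y=Z_1$. Hence, by \eqref{force},
\begin{equation}\label{p1}
 p'=p\,P[\partial_\theta Z_1]+O(\mu^2)=O(\nu\mu).
\end{equation}

Next take $Y=Z_0$. Since $c((\Lambda+1)Z_0)=\frac14$, \eqref{ids} and \eqref{Pmom} give
\begin{gather*}
 P[Z_0]=2\pi+pA+r_0,\qquad r_0=O(\mu),\\
 P[\partial_\theta Z_0]=v+O(\mu),\qquad P[(\Lambda+1)Z_0]=\pi+O(\nu),\qquad P[\partial_3Z_0]=O(\nu).
\end{gather*}
Thus $P[Z_0]'=p^2-\pi b+O(\nu\mu)$. As $b=(\log\lambda)'$, the second equation in \eqref{ode} holds, with $p$ in place of $\tilde p$, for $\log\tilde\lambda=\log\lambda+(pA+r_0)/\pi$. We also obtain
\begin{equation}\label{b}
 \pi b=p^2(1-A_\theta)-r_0'+O(\nu\mu).
\end{equation}

Return to \eqref{p1}. Put $X_1=X[\partial_\theta Z_1]=O(\nu)$ and note that $d(\partial_\theta^2Z_1)=D_{\theta\theta\theta}$. By \eqref{PE}, \eqref{ids}, \eqref{Xd} and \eqref{Xmom},
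\[
 P[\partial_\theta Z_1]=-b(1-A_\theta)+X_1'+\frac{4\pi}3p^2D_\theta D_{\theta\theta\theta}+O(\nu\mu).
\]
We multiply by $p$ and substitute \eqref{b}. Since $p'=O(\nu\mu)$ and $\theta'=v$,
\[
 pX_1'=(pX_1)'+O(\nu^2\mu),\qquad p(1-A_\theta)r_0'=\big(p(1-A_\theta)r_0\big)'+O(\nu^2\mu).
\]
Consequently, for some $H=O(\nu^2)$,
\[
 (p-H)'=-\frac{p^3}\pi k(\theta)+O(\mu^2),\qquad k=(1-A_\theta)^2-\frac{4\pi^2}3D_\theta D_{\theta\theta\theta}.
\]
The mean of $k$ is $\Gamma$. If $k_1$ is a periodic primitive of $k-\Gamma$, then $(p^2k_1)'=p^3(k-\Gamma)+O(\nu^2\mu)$. We take $\tilde p=p-H+p^2k_1/\pi$.
\end{proof}

\begin{corollary}\label{cor:rates}
As $T\to\infty$, $\lambda=t^\beta(1+o(1))$ and $v=\sqrt{\pi\beta}\,\nu(1+o(1))$, uniformly on $[T,T_1]$. If $u$ is controlled on $[T,\infty)$, then \eqref{rates} holds.
\end{corollary}

\begin{proof}
Let $I=\tilde p\tilde\lambda^\Gamma$. Since $\nu^2/\lambda\asymp1/t$ and $1/\beta=1+2\Gamma$, \eqref{ode} gives
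\[
 \frac d{dt}\log I=O\Big(\frac{\nu^{1/2}}t\Big),\qquad \frac d{dt}\tilde\lambda^{1/\beta}=\frac{I^2}{\pi\beta}\big(1+O(\nu^{\frac34})\big).
\]
By Lemma~\ref{lem:past}, $I(T)=\sqrt{\pi\beta}+o(1)$ and $\tilde\lambda(T)^{1/\beta}=T(1+o(1))$. Integration proves the first assertion. On $[T,\infty)$, $I$ has a positive limit. Hence $\lambda\sim\lambda_\infty t^\beta$ and $v^2\sim\pi\beta\lambda/t$. We then integrate $\dot\theta=v/\lambda$ and $|\dot z|\lesssim\mu$.
\end{proof}

\subsection{The momentum and the unstable modes}
Define $\Pi=P[Z_2]+vX[\partial_3Z_1]+\ell X[\partial_3Z_2]$.

\begin{lemma}\label{lem:exit}
On $[T,T_1]$,
\[
 \Pi=M\ell+O(\bar m),\qquad \Pi'=O(m\bar m),\qquad \alpha'=\Omega\alpha+O(\nu^2).
\]
\end{lemma}

\begin{proof}
For $j=1,2$ we have $d(\partial_3Z_j)=0$. Hence $X[\partial_3Z_j]=O(\bar m)$ and $X[\partial_3Z_j]'=E[\partial_3Z_j]+O(\nu\bar m)$. The first formula follows from \eqref{PE} and \eqref{Xmom}. Since $\partial_\theta Z_2=-\partial_3Z_1$ and $(\Lambda+1)Z_2=\partial_3Z_0$, \eqref{Pd} and \eqref{force} give
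\[
 P[Z_2]'=-\sum_jw_jP[\partial_3Z_j]+O(m^2)=-\sum_jw_jE[\partial_3Z_j]+O(m^2).
\]
The second equality uses the antisymmetry of $\ip{Z_i}{\partial_3Z_j}$. The term $j=0$ is $O(m\bar m)$. The other two cancel in $\Pi'$ up to $O(m\bar m)$, because $|w'|\lesssim m$.

Finally $P[\Psi]=E[\Psi]$. By \eqref{Xd} and \eqref{Pd}, $X[\Psi]'=P[\Psi]+O(\nu m)$ and $P[\Psi]'=\Omega^2X[\Psi]+O(\nu^2)$. Since $\Omega'=O(\nu)$, the equation for $\alpha$ follows.
\end{proof}

\section{The remainder}\label{sec:rem}

\begin{proposition}\label{prop:rem}
Suppose $u$ is controlled and $|\alpha|\le m_0$ on $[T,T_1]$. Then $\lambda^{1/2}\|\eps\|_\infty+|b|=o(m)$ on $[T,T_1]$ as $T\to\infty$, uniformly in $T_1$ and in the parameters.
\end{proposition}

\begin{proof}
\emph{Step 1: the distant past.} Work in the frame at $t_0\in[T,T_1]$. Let $\chi(s)$ be a cutoff at scale $S$, equal to one for $s\ge-S/4$ and to zero for $s\le-S/2$. By \eqref{point} and \eqref{change}, the integral of $|F|$ over the part of a backward light cone with $t\asymp2^{-j}t_0$ is $O(2^{-j\beta/2})$. These terms are summable. For $s\ge-S/8$, the kernel of $\cR$ is $O(1/S)$ on the support of $1-\chi$. Hence
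\begin{equation}\label{split}
 \eps=(\cR-\cG)(\chi q^5)+\cR(\chi g)+O(\nu^2)\qquad(-S/8\le s\le0),
\end{equation}
uniformly in $y$.

\emph{Step 2: a limit.} Take any sequence of such solutions with $T\to\infty$, and any times $t_0\in[T,T_1]$. After extraction, $\theta(t_0)$ converges modulo the period. Let $V,L,Z_j,\Theta_j,\Psi,\Omega$ refer to the limit.

By Lemmas~\ref{lem:slow} and~\ref{lem:acc}, the first term in \eqref{split} has Lipschitz constant $O(m)$. On $[-R,0]\times B_R$ the second term depends only on $g$ in the region $|y|\ge|s|-2R$. There $\|g(s)\|_{L^2}\lesssim_Rm\jb s^{-2}$, so the energy inequality bounds the second term in $H^1([-R,0]\times B_R)$ by $C_Rm$. Use Rellich's theorem and the inequality $\int\sup_s|f|^2dy\lesssim\|f\|_2^2+\|f\|_2\|f_s\|_2$. Along a subsequence we obtain a bounded function $\eta$ on $(-\infty,0]\times\R^3$ with
\begin{equation}\label{conv}
 \sup_{-R\le s\le0}|\eps/m-\eta|\to0\quad\text{in }L^2(B_R),\quad\text{for every }R .
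\end{equation}
By Lemma~\ref{lem:acc}, $w_i'/m$ converges locally uniformly to a bounded function $\mathsf a_i(s)$. Since $\Box\eps=g-q_{ss}$, the limit satisfies
\begin{equation}\label{limit}
 \eta_{ss}+L\eta+\sum_i\mathsf a_iZ_i=0,\qquad \ip\eta{\Theta_i}=0 .
\end{equation}
The vector $\kappa(s)=\ip{\eta(s)}\Psi$ is bounded on $s\le0$ and solves $\kappa_{ss}=\Omega^2\kappa$. Thus $\kappa=e^{s\Omega}\kappa(0)$. The corresponding pairings of $\eps/m$ with the frozen $\Psi$ have bounded second derivatives, so they converge in $C^1$ up to $s=0$. As $\alpha/m\to0$, we get $\kappa_s(0)+\Omega\kappa(0)=0$. Hence $\kappa=0$.

\emph{Step 3: the limit vanishes.} Fix $\zeta\in C_c^\infty(0,1)$, and let $*$ denote convolution in $s$. Then $m^{-1}\zeta_{ss}*u$ converges to
\[
 \psi=\zeta_{ss}*\eta+\sum_i(\zeta*\mathsf a_i)Z_i=-L(\zeta*\eta).
\]
The source $m^{-1}\zeta_{ss}*F=m^{-1}(\zeta*\partial_s^2q^5+\zeta_{ss}*g)$ converges locally to $V\psi$, in the sense of \eqref{conv}. On a fixed backward light cone it is $O(\jb y^{-7/2})$, by \eqref{point}, \eqref{far} and $mS\ge1$. We can therefore pass to the limit in $u=\cR F$, and find $\psi=\cR(V\psi)$.

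By Proposition~\ref{prop:liou}, $L(\zeta_s*\eta)=-\psi_s=0$. Lemma~\ref{lem:bdd} and the orthogonality in \eqref{limit} give $\zeta_s*\eta=0$. Since $\zeta$ is arbitrary, $\eta$ is independent of $s$, and so are the $\mathsf a_i$. The bound $|b|\lesssim m$ forces $\mathsf a_0=0$. Test \eqref{limit} against $Z_i$, $i=1,2$, cut off at radius $R$. The cutoff error is $O(R^{-4})$ on an annulus of volume $O(R^3)$, so $\mathsf a_1=\mathsf a_2=0$. Lemma~\ref{lem:bdd} now gives $\eta=0$.

\emph{Step 4: uniformity in space.} The sequence was arbitrary, so $|w'|=o(m)$ uniformly on $[T,T_1]$. On $[T/2,T]$ we have $|w'|+|b|\lesssim m_0$ by Lemmas~\ref{lem:past} and~\ref{lem:acc}.

We claim that $\cR(\chi g)(0,y)=o(m)$ uniformly in $y$. For $|y|\ge R$ it is $O(m/R)$ by Lemma~\ref{lem:slow}. For $|y|\le R$, the part $|y'|\ge2R$ of the integral is $O(mR^{-3/2})$. The remaining part is $o(m)$, by \eqref{conv} and Cauchy--Schwarz. This proves the claim.

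Now \eqref{split} and Lemma~\ref{lem:slow} give $\eps(0,y)=\mathcal B(0,y)+o(m)$ uniformly in $y$. We have $b'=o(m)$ and $\int\partial_\lambda q^5=2\pi$ at $s=0$. Dominated convergence thus gives $\mathcal B(0,y)=-\frac12b(t_0)+o(m)$ for $|y|\le1$. By \eqref{conv} with $\eta=0$, it follows that $b(t_0)=o(m)$, uniformly in $t_0$. Hence $\sup|\mathcal B|=o(m)$ and $\|\eps(0)\|_\infty=o(m)$.
\end{proof}

\section{Selection and identification of the solution}\label{sec:select}

\subsection{A global controlled solution}
Fix $T$ large. Let $\cE=(\alpha/m_0,\Pi/\mu)$, and let $|\cE|$ be the larger of the norms of its two components. If $|\cE(T)|\ge1$, put $T_1=T$. Otherwise let $T_1$ be the supremum of the times up to which $u$ is controlled and $|\cE|<1$.

In the second case, Corollary~\ref{cor:rates}, Lemma~\ref{lem:exit} and Proposition~\ref{prop:rem} strictly improve every inequality in \eqref{boot}. A smooth solution can be continued as long as it is bounded, and the modulation continues with it. Thus $T_1<\infty$ implies $|\cE(T_1)|=1$.

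Such an exit is transverse. If $|\alpha|=m_0$, then $(|\alpha/m_0|^2)'>0$, because $\Omega$ is positive definite and $\nu^2\ll m_0$. If $|\Pi|=\mu$, then $((\Pi/\mu)^2)'>0$, because $-\mu'/\mu\asymp\nu^2$ and $|\Pi'|/\mu\lesssim m\bar m/\mu\ll\nu^2$.

Suppose $T_1<\infty$ for all parameters in the ball \eqref{params}. By transversality and continuous dependence, $\cE(T_1)/|\cE(T_1)|$ is a continuous map from this ball to a sphere. By Lemmas~\ref{lem:past} and~\ref{lem:exit},
\[
 \cE(T)=\Big(\frac{2\Omega(0)a}{m_0},\frac{M\ell_0}\mu\Big)+o(1).
\]
On the boundary of the ball we therefore have $T_1=T$, and the map has degree $\pm1$ there. This is impossible. Hence some parameter gives a solution that is controlled on $[T,\infty)$. It satisfies \eqref{rates} by Corollary~\ref{cor:rates}.

\subsection{The free wave}
Put $\Phi=(vZ_1+\ell Z_2)^\gamma$ and $\vec\eps=(\eps,u_t-\Phi)\in\cH$. This pair solves the free wave system with source $(f_1,f_2)=(-bZ_0^\gamma,\ g-\Phi_t)$. In the frame at $t_0\ge2T$, for $-S/2\le s\le0$,
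\[
 |\nabla f_1|+|f_2|\lesssim m\varrho^{-2},\qquad |z(s)|\lesssim\mu S\ll R:=\nu^{-1}.
\]
A free wave $\phi$ of unit energy satisfies the standard local energy estimate $\int_\R\int_{|y|\le R}|\nabla_{s,y}\phi|^2\lesssim R$. We use it on $|y|\le R$, and energy conservation on $|y|>R$. This gives
\[
 \int_{-S/2}^0\!\int\big(|\nabla f_1||\nabla\phi|+|f_2||\phi_s|\big)\lesssim mS^{\frac12}R^{\frac12}+mSR^{-\frac12}\lesssim\nu^{\frac25}.
\]
Let $\mathcal W$ be the free wave group. By duality, the oscillation of $\mathcal W(-t)\vec\eps(t)$ in $\cH$ over $[t_0/2,t_0]$ is $O(\nu(t_0)^{2/5})$. This is summable over dyadic $t_0$, so $\mathcal W(-t)\vec\eps(t)$ converges in $\cH$. Since $\|\Phi\|_2\lesssim\nu$, we obtain \eqref{decomp}, and $\vec u$ is bounded in $\cH$. Translating $T$ to zero completes the proof of Theorem~\ref{thm:loop}.\qed

\subsection{Exclusion of fixed profiles}
We use the following consequence of weak orthogonality \cite[Proposition~5.5]{CHS}. Suppose that, along $t_n\to\infty$, two expressions of the form \eqref{FP}, each with nonzero profiles in separated frames, differ by $o_{\cH}(1)$. Then the free waves agree, and the two lists agree up to permutation and similarities.

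\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:loop} to the normalized loop of Proposition~\ref{prop:rings}. Fix $\theta_*$. Since $\theta(t)$ is continuous and tends to infinity, there are times $t_n\to\infty$ with $\theta(t_n)=\theta_*$ modulo the period. By \eqref{decomp}, any decomposition \eqref{FP} along these times has exactly one profile, and it is similar to $(Q_{\theta_*},0)$. The loop meets a continuum of similarity classes, so no countable set of solitons serves for all $\theta_*$.
\end{proof}

\appendix
\section{The two-ring state and its kernel}\label{app}

We prove Proposition~\ref{prop:rings}. The notation of this appendix is independent of the preceding sections. All limits are taken as $n\to\infty$.

\subsection{The approximate solution}
Let $\cA=-\Delta+\frac34$ on $\Sp^3$. Its inverse has kernel $1/(4\pi|X-X'|)$. The constant $\kappa=(\frac34)^{1/4}$ solves $\cA\kappa=\kappa^5$. Put
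\[
 \sL=\log n,\qquad \delta=\sL^{-\frac12},\qquad \eta=\sL^{-\frac34}.
\]
For parameters $(\varsigma,s)\in[-1,1]\times[\frac12,2]$, define $c$ and $\sigma>0$ by
\[
 c=\frac{\pi\kappa}{n\sL}(1-\eta\varsigma),\qquad c^4=3\sigma^2\Big(1+\frac{\sigma^2}4\Big).
\]
Let $\xi_j$ run over the $2n$ points $(\iota s\delta,\sqrt{1-s^2\delta^2}\,e^{2\pi ik/n})$, where $\iota=\pm1$ labels the ring. With $d_j=|X-\xi_j|$, the bubbles $B_j=c(d_j^2+\sigma^2)^{-1/2}$ solve $\cA B_j=B_j^5$. Set $\Sigma=\sum B_j$ and $U_*=\kappa-\Sigma$.

On the cell of points closest to $\xi_j$, write $U_*=-B_j+H_j$. There $|H_j|\lesssim1$ and $|\nabla H_j|\lesssim n$. The sum of $|\xi_l-\xi_j|^{-1}$ is $\frac n\pi(\sL+O(1))$ over the ring of $\xi_j$, and $O(n\log\sL)$ over the other ring. Hence, on the cell,
\[
 H_*:=H_j(\xi_j)=\kappa\eta\varsigma+o(\eta),\qquad B_j|H_j-H_*|\lesssim1 .
\]
Let $\mathcal S=\Sigma+\sum B_j^3$ and $V_0=5\kappa^4+5\sum B_j^4$. Expanding on each cell, we find for $\|\phi\|_\infty\le1$ that
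\begin{equation}\label{A:err}
 U_*^5-\cA U_*=5H_*\sum B_j^4+O(\mathcal S),\qquad 5(U_*+\phi)^4=V_0+O(\|\phi\|_\infty+\mathcal S).
\end{equation}
Direct integration gives
\begin{equation}\label{A:pot}
 \|\cA^{-1}\mathcal S\|_\infty\lesssim\sL^{-1},\qquad \cA^{-1}B_j^4\lesssim\frac\sigma{\sigma+d_j}.
\end{equation}
On the cell of $\xi_j$, the second bound summed over the other bubbles is $O(\sigma n\sL)=o(1)$.

\subsection{The linear estimate}
Near $\xi_j$ let $y$ be normal coordinates divided by $\sigma$, with $y_1,y_2$ in the directions of $\Re z_1,\Im z_1$. Then $\sigma^{1/2}B_j\to W=3^{1/4}\jb y^{-1}$. The $G$-invariant functions are even in $y_3$. Among such functions the $\dot H^1$ kernel of $-\Delta-5W^4$ is spanned by $W_0=\Lambda W$, $W_1=\partial_1W$ and $W_2=\partial_2W$ \cite{BE}.

Choose $\vartheta_k\in C_c^\infty$ with $\int\vartheta_kW_l=\delta_{kl}$, where $\vartheta_0$ is radial and $\vartheta_k/y_k$ is radial for $k=1,2$. Let $\tau_{\iota k}$ equal $\sigma^{-2}\vartheta_k(y)$ at each bubble of the ring $\iota$, and zero elsewhere. Put $l_{\iota k}(\psi)=\int\vartheta_k\psi\,dy$, computed at one bubble of that ring. Let $\kappa_0=\int5W^4W_0=-\frac12\int W^5\ne0$.

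\begin{lemma}\label{A:lin}
Let $\psi$ be $G$-invariant, with all $l_{\iota k}(\psi)=0$ and $\int\psi z_1=0$. Suppose $\|\psi\|_\infty$, $\mathsf a_\iota$ and $\mathsf b_{\iota k}$ are bounded, and
\[
 \psi=\cA^{-1}\Big(V_0\psi+\sum\mathsf b_{\iota k}\tau_{\iota k}+\sum_\iota\mathsf a_\iota\sum_{j\in\iota}5B_j^4\Big)+o_{L^\infty}(1).
\]
Then $\mathsf b_{\iota0}+\kappa_0\mathsf a_\iota$, $\mathsf b_{\iota1}$ and $\mathsf b_{\iota2}$ tend to zero. If also $\mathsf a_\iota\to0$, then $\|\psi\|_\infty\to0$.
\end{lemma}

\begin{proof}
Along a subsequence, $\cA^{-1}(5\kappa^4\psi)$ converges uniformly. By \eqref{A:pot}, the other terms tend to zero in $L^1$. The limit therefore solves $\cA f=5\kappa^4f$, so it is a first spherical harmonic. It is invariant under rotations of $z_2$ and orthogonal to $z_1$. Hence it vanishes.

It follows that $|\psi|\lesssim\sigma/(\sigma+d_j)+o(1)$ on each cell. In the coordinates $y$, $\psi$ converges locally uniformly along a subsequence to some $\psi_\iota\in\dot H^1$, with
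\[
 (-\Delta-5W^4)\psi_\iota=\sum_k\mathsf b_{\iota k}\vartheta_k+5\mathsf a_\iota W^4
\]
for the limiting coefficients. Testing against $W_k$ proves the first assertion. If $\mathsf a_\iota\to0$, then $\psi_\iota$ lies in the kernel and is orthogonal to the $\vartheta_k$. Thus $\psi_\iota=0$.
\end{proof}

\subsection{Existence}
We impose the further symmetries $z_1\mapsto-z_1$ and $z_1\mapsto\bar z_1$. Only the functionals $l_{+0},l_{+1}$ and the functions $\tau_0=\tau_{+0}+\tau_{-0}$, $\tau_1=\tau_{+1}-\tau_{-1}$ then remain. On continuous symmetric functions consider the problem
\[
 \phi-\cA^{-1}(V_0\phi+\mathsf b_0\tau_0+\mathsf b_1\tau_1)=f,\qquad l_{+0}(\phi)=l_{+1}(\phi)=0 .
\]
It is Fredholm of index zero. Lemma~\ref{A:lin} gives, by contradiction, $\|\phi\|_\infty+|\mathsf b|\lesssim\|f\|_\infty$. By \eqref{A:err}, \eqref{A:pot} and the contraction principle, there are $\phi$ and $\mathsf b$ of size $O(\eta)$, continuous in $(\varsigma,s)$, such that $U=U_*+\phi$ solves
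\[
 \cA U-U^5=\mathsf b_0\tau_0+\mathsf b_1\tau_1 .
\]
Lemma~\ref{A:lin}, applied to $\phi/\eta$ with $\mathsf a_\iota=H_*/\eta$, gives
\begin{equation}\label{A:b0}
 \mathsf b_0=-\kappa_0\kappa\eta\varsigma+o(\eta).
\end{equation}

We next describe $U$ at scale $\delta$, in the coordinates $\omega=z_1/\delta$ and $(\arg z_2)/\delta$. We have $|\cA\phi|\lesssim\eta+\mathcal S+\sum B_j^4$. Differentiating the Green kernel gives $|\nabla\phi|\lesssim\eta$ at distance $\gtrsim\delta$ from the rings. There $\Sigma$ is a Riemann sum for the potential of two circles of density $\frac{cn}{2\pi}(1+O(\delta^2))$. Hence, for a constant $\kappa_n=\kappa+O(\eta)$,
\begin{equation}\label{A:U}
 U=\kappa_n+\kappa\delta^2\big(\mathsf g+O(\sL^{-\frac14})\big),\qquad \mathsf g=\log|\omega-s|+\log|\omega+s|,
\end{equation}
in $C^1$ on compact sets avoiding $\omega=\pm s$. Elliptic estimates upgrade this to $C^2$, since the Laplacian of $U/\delta^2$ in these coordinates is $\frac34U-U^5=O(\eta)$ in $C^1$.

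For $A\in\C$ put $f_A=\Re(\bar Az_1)$, and let $J_AU=\nabla f_A\cdot\nabla U-\frac12f_AU$. This is the action of the conformal field $\nabla f_A$. By \eqref{A:U}, in $C^1$ on the same sets,
\begin{equation}\label{A:J}
 J_AU=\kappa\delta\big(\mathsf j_A+O(\sL^{-\frac14}|A|)\big),\qquad
 \mathsf j_A=\Re\Big(-\frac{\bar A\omega}2+\frac A{\omega-s}+\frac A{\omega+s}\Big).
\end{equation}
At each bubble, $\sigma^{3/2}J_AU\to-(\Re A)W_1-(\Im A)W_2$ in distributions.

Let $\mathcal F$ be the integral of $(\cA U-U^5)J_1U$ over the tube $|\omega-s|<\frac14$. The integrand is the divergence of
\[
 -(J_1U)\nabla U+\Big(\frac12|\nabla U|^2+\mathsf F(U)\Big)\nabla f_1,\qquad \mathsf F(U)=\frac{U^2}8-\frac{U^6}6 .
\]
We have $\mathsf F(\kappa)=0$ and $\mathsf F'(\kappa)=-\kappa/2$. The flux of $\mathsf F(\kappa_n)\nabla f_1$ is $O(\eta\delta^3)$, since $\Delta f_1=-3f_1$. With $\mathbf n$ the outer normal of the circle $|\omega-s|=\frac14$, \eqref{A:U} and \eqref{A:J} give
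\[
 \frac{\mathcal F}{2\pi\kappa^2\delta^3}=\oint\Big(-\mathsf j_1\partial_{\mathbf n}\mathsf g+\frac12(|\nabla\mathsf g|^2-\mathsf g)\mathbf n_1\Big)+o(1)=\pi\Big(s-\frac1s\Big)+o(1).
\]
By this formula, \eqref{A:b0} and the Poincar\'e--Miranda theorem, there are parameters with $\mathsf b_0=\mathcal F=0$. They satisfy $s\to1$. For them $0=\mathcal F=\mathsf b_1\int\tau_{+1}J_1U$, and the last integral is nonzero. Thus $\mathsf b_1=0$, and $U$ is an exact smooth solution.

On $\{z_2=0\}$ we have $U=\kappa+O(\eta)$, which proves (1). On each cell $|U|=B_j+O(1)$. Hence the quantity in (3) equals
\[
 \sqrt2\,\kappa\,\frac c\sigma\,(1+s\delta|\cos\vartheta|)^{\frac12}\big(1+O(\eta)\big).
\]
Since $\eta\ll\delta$, it is not constant.

\subsection{The kernel}
The fields $J_1U$, $J_iU$ and $\partial_{\arg z_1}U$ are nonzero, and they have different parities in $(\Re z_1,\Im z_1)$. So they are independent. It remains to show that the $G$-invariant kernel of $\cA-V$, where $V=5U^4$, has dimension at most three.

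Let $D_\iota=\sum_{j\in\iota}\sigma\partial_\sigma B_j$, where $c$ varies with $\sigma$. At a bubble $\xi_j$ of the ring $\iota$, $\sigma^{1/2}D_\iota\to-W_0$, and the other terms of $D_\iota$ add up to $\frac\kappa2+o(1)$. On the other ring $D_\iota=o(1)$. The expansion on cells used for \eqref{A:err} then gives
\begin{equation}\label{A:D}
 (\cA-V)D_\iota=-\frac\kappa2\sum_{j\in\iota}5B_j^4+o(1)\sum_jB_j^4+O(\mathcal S).
\end{equation}
Let $\chi_\iota(\omega)$ be a cutoff equal to one for $|\omega-\iota|\le\frac14$ and to zero for $|\omega-\iota|\ge\frac12$. By the limits at the bubbles, every $G$-invariant $\psi$ has a unique decomposition
\[
 \psi=\sum_\iota\big(\chi_\iota J_{A_\iota}U+a_\iota D_\iota\big)+\tilde\psi,\qquad l_{\iota k}(\tilde\psi)=0,
\]
with $A_\iota\in\C$ and $a_\iota\in\R$. Suppose the kernel has dimension at least four along a sequence of $n$. Then it contains some $\psi\ne0$ with $\int\tilde\psi z_1=0$ and $\Im A_+=0$. Since each $J_AU$ lies in the kernel,
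\[
 (\cA-V)\tilde\psi=\sum_\iota[\Delta,\chi_\iota]J_{A_\iota}U-\sum_\iota a_\iota(\cA-V)D_\iota .
\]
By \eqref{A:J}, each commutator is $\kappa\delta^{-1}\big([\Delta_\omega,\chi_\iota]\mathsf j_{A_\iota}+O(\sL^{-1/4}|A_\iota|)\big)$, and it is supported in a tube of radius $O(\delta)$. The main term has zero integral in $\omega$. The kernel of $\cA^{-1}$, integrated over $\arg z_2'$, is $-\frac1{2\pi}\log|z_1-z_1'|+O(1)$. The potential of the commutator is therefore $O(\delta|A_\iota|)$. By \eqref{A:D} and Lemma~\ref{A:lin} with $\mathsf b=0$, an argument by contradiction yields
\[
 \|\tilde\psi\|_\infty+|a_+|+|a_-|\lesssim\delta(|A_+|+|A_-|).
\]

We may thus normalize $|A_+|+|A_-|=1$ and assume that the $A_\iota$ converge. Along a subsequence, $\psi/(\kappa\delta)$ converges in $C^1_{\rm loc}$ away from $\omega=\pm1$. The limit is harmonic. It depends only on $\omega$, because the period in the third coordinate tends to zero. It differs from $\sum\chi_\iota\mathsf j_{A_\iota}$ by a bounded function, so it equals
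\[
 \psi_\infty=\Re\Big(\frac{A_+}{\omega-1}+\frac{A_-}{\omega+1}\Big)+\text{constant}.
\]
Apply Green's identity on the tube $|\omega-\iota|<\frac14$ to the two kernel elements $\psi-J_{A_\iota}U$ and $J_AU$, with $A$ arbitrary. In the limit $\psi_\infty-\mathsf j_{A_\iota}$ is harmonic near $\iota$, and the identity says that its gradient vanishes at $\iota$. This gives
\[
 2\bar A_+=A_--A_+,\qquad 2\bar A_-=A_+-A_- .
\]
Hence $A_-=-A_+$ and $\Re A_+=0$. Since $\Im A_+=0$, both vanish, contrary to the normalization. This proves (2) and completes the proof of Proposition~\ref{prop:rings}.\qed

\end{document}
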